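\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{exa}[theo]{Example}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\g{\mathfrak g}
\def\h{\mathfrak h}
\def\p{\mathfrak p}
\def\sE{\mathcal E}
\def\sX{\mathcal X}
\def\eps{\varepsilon}
\def\vol{\operatorname{vol}}

\title{Scaling limits of symmetric random walks on countable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which symmetric random walks on infinite countable groups have a scaling limit. Suppose that such a walk satisfies a local limit theorem, with an arbitrary limit space and arbitrary rescaling maps. We prove that the group is finitely generated and virtually nilpotent, and that the rescaling can be taken linear in the Malcev Lie algebra. The limit is an operator-stable L\'evy process on a simply connected nilpotent Lie group whose dimension is the Hirsch length. The rescaling is read off from an explicit family of convex bodies built from the step distribution, and these bodies yield a necessary and sufficient condition for the limit to exist. No moment or regularity assumption is made.
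\end{abstract}

\tableofcontents

\section{Setting the scene}

This work is about the converse of limit theorems for random walks on groups. Its starting point is the monograph \cite{CKSWZ} of Chen, Kumagai, Saloff-Coste, Wang and Zheng, which proves functional and local limit theorems for a class of stable-like walks on torsion free nilpotent groups. That monograph opens with three questions, which we paraphrase.
\begin{itemize}
\item Which processes occur as limits of rescaled random walks?
\item Which step distributions lead to a given limit?
\item Starting from the step distribution, how does one find the rescaling, or decide that there is none?
\end{itemize}
Its authors single out the last question as a major problem and construct the rescaling for their class of measures. We treat the three questions for every symmetric step distribution on every countable group.

\subsection{The abelian case}

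For walks on $\mathbb Z^d$ normalized by matrices, the answers are classical. Full limits are operator-stable \cite{Sharpe}, and convergence is governed by the rescaled L\'evy exponents \cite{MS}. The matrices can be built from truncated second moments of one-dimensional projections \cite{HK,Griffin}.

Even on $\mathbb Z$, however, linear normalization is an assumption. A walk with jumps $\pm1$ and $\pm n$, with $n$ huge, behaves for a long time like a walk on $\mathbb Z^2$. A measure with infinite support can produce such episodes at infinitely many scales. One might therefore expect limits of higher dimension that no linear normalization detects. On infinitely generated groups one might also expect totally disconnected limits. We show that such limits can occur only along subsequences.

\subsection{An example on the Heisenberg group}

\begin{exa}\label{ex:H}
Let $e_1,e_2$ be the standard generators of $\mathbb H_3(\mathbb Z)$ and let $e_3$ be their commutator. Let $\mu$ be any symmetric generating probability measure carried by $\langle e_1\rangle\cup\langle e_2\rangle\cup\langle e_3\rangle$. Set
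\[
a_i(t)=\inf\Big\{r>0:\ t\sum_{n\in\mathbb Z}\mu(e_i^n)\min(1,n^2/r^2)\le1\Big\},\qquad a=\max(a_3,a_1a_2).
\]
Our results show that the only candidate for a rescaling is $\operatorname{diag}(1/a_1,1/a_2,1/a)$, up to a bounded linear factor. For power laws this gives the three regimes of \cite[Example 1.5]{CKSWZ}. If $a_3/(a_1a_2)$ is unbounded but does not tend to infinity, then the walk satisfies no local limit theorem, in any space and under any rescaling. We verify this in Subsection \ref{S:ex}.
\end{exa}

Section \ref{S:intro} states the results and discusses earlier work. Section \ref{S:D} shows that a scaling limit forces the group to be virtually nilpotent, and Section \ref{S:K} shows that it forces our convex bodies to be doubling. Sections \ref{S:weak} and \ref{S:LLT} deduce limit theorems along subsequences from this doubling. Section \ref{S:id} identifies the limit and proves the main results. Section \ref{S:comp} treats discrete time and examples.

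\subsubsection*{Notation}
The letters $c,C$ denote positive constants that do not depend on $t$ and may change from line to line. The closed Euclidean ball of radius $r$ in $\R^d$ is $B(r)$. A family indexed by $t$ is \emph{precompact} if every sequence $t_k\to\infty$ has a subsequence along which the family converges. The limits so obtained are its \emph{limit points}.

\section{Introduction}\label{S:intro}

\subsection{The question}

Throughout, $\Gamma$ is an infinite countable group with identity $e$, and $\mu$ is a symmetric probability measure whose support generates $\Gamma$. Let $(X_t)_{t\ge0}$ be the continuous time walk driven by $\mu$ and started at $e$. Its law at time $t$ is
\[
h_t=\exp(-t)\sum_{n\ge0}\frac{t^n}{n!}\mu^{(n)}.
\]
For aperiodic $\mu$, the local statements below hold equally in discrete time (Proposition \ref{P:disc}).

The following definition is in the style of \cite{CH}. It puts no group structure, semigroup property or self-similarity on the limit.

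\begin{defin}\label{D:LLT}
The walk \emph{satisfies a local limit theorem} if there are
\begin{itemize}
\item a locally compact separable metric space $M$, a point $o\in M$ and a Radon measure $m$ on $M$;
\item a continuous function $q:M\times M\to[0,\infty)$ with $\int q(o,w)\,m(dw)=1$;
\item maps $\phi_t:\Gamma\to M$ with $\phi_t(e)=o$, and numbers $v_t>0$,
\end{itemize}
such that, as $t\to\infty$, the measures $v_t^{-1}\sum_{x}\delta_{\phi_t(x)}$ converge vaguely to $m$ and
\[
\sup_{x,y\in\phi_t^{-1}(M')}\big|v_th_t(x^{-1}y)-q(\phi_t(x),\phi_t(y))\big|\to0\qquad\text{for every compact }M'\subset M.
\]
\end{defin}

There is also a notion of scaling limit that involves no choices. Set
\[
D_t(x)=\big(1-h_t(x)/h_t(e)\big)^{1/2}.
\]
The \emph{diffusion distance} $D_t(x^{-1}y)$ is a left-invariant metric. Up to a constant factor, it is the $\ell^2$ distance between the laws at time $t/2$ of the walks started at $x$ and at $y$. Let $\sX_t$ be the set $\Gamma$ with this metric and the probability measure $h_t$.

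A \emph{metric measure space} is a complete separable metric space with a probability measure of full support, considered up to measure preserving isometry. A sequence of such spaces \emph{converges} if, for every $n$, the matrix of distances between $n$ independent random points converges in law to the corresponding matrix of the limit space. The limit is unique \cite[$3\frac12.5$]{GrBook}. A convergent sequence and its limit can be embedded isometrically in one complete separable metric space so that the measures converge weakly \cite[Theorem 5 and Lemma 5.8]{GPW}.

\subsection{Ingredients and results}\label{S:res}

\subsubsection*{The convex bodies}
Suppose that $\Gamma$ is finitely generated and virtually nilpotent. Fix any torsion free nilpotent subgroup $N$ of finite index $\iota$. Write $\Gamma=\bigsqcup_{\gamma\in T}N\gamma$ with $e\in T$, and set $\pi(n\gamma)=n$.

By Malcev's theorem, $N$ is a lattice in a simply connected nilpotent Lie group $G$. Its dimension $d\ge1$ is the Hirsch length of $\Gamma$. We identify $G$ with its Lie algebra $\g$ through the exponential map, and write $*$ for the product. Thus $x^k=kx$. The Haar measure $\vol$ is normalized so that $N$ has covolume one.

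Let $\iota\bar\mu$ be the law of the position of the discrete time walk at its first return to $N$. The measure $\bar\mu$ is symmetric, by reversal of paths, and its support generates $N$. Let $Y$ be the walk on $N$ that jumps from $x$ to $xy$ at rate $\bar\mu(y)$. If $\Gamma$ is itself torsion free nilpotent, one may take $N=\Gamma$, and then $\bar\mu=\mu$ and $Y=X$.

For a compact symmetric set $S\subset\g$, let $\langle S\rangle$ be the convex hull of $S$ and of all iterated brackets of elements of $S$. Define
\begin{gather*}
\Xi_t=\Big\{\xi\in\g^*:\ t\sum_{x\in N}\bar\mu(x)\min(1,\xi(x)^2)\le1\Big\},\\
K_t^0=\{x\in\g:\ |\xi(x)|\le1\text{ for all }\xi\in\Xi_t\},\qquad K_t=\langle K_t^0\rangle .
\end{gather*}
For large $t$, the set $K_t$ is a convex body (Lemma \ref{L:K}). A family of linear isomorphisms $A_t:\g\to\R^d$ is \emph{adapted} if $B(c)\subset A_tK_t\subset B(C)$ for large $t$. Adapted families exist by John's ellipsoid theorem, and any two differ by a bounded factor. The basic condition on $\mu$ is
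\begin{itemize}
\item[(F)] $\vol K_{2t}\le C\vol K_t$ for all large $t$.
\end{itemize}

\subsubsection*{L\'evy pairs}
A \emph{pair} $\p=(b,\psi)$ consists of a nilpotent Lie bracket $b$ on $\R^d$ and a symmetric L\'evy exponent
\[
\psi(\xi)=\tfrac12Q(\xi)+\int(1-\cos\xi\cdot x)\,\nu(dx).
\]
Pairs converge when the brackets converge and the exponents converge locally uniformly. The group $GL_d(\R)$ acts continuously on pairs by push-forward, and two pairs in one orbit are \emph{isomorphic}. A pair is \emph{full} if there is no proper subalgebra $\h$ of $(\R^d,b)$ such that $\psi=0$ on $\h^\perp$.

The bracket $b$ defines a group $G_\bullet=(\R^d,\bullet)$ by the Campbell--Hausdorff formula. Let $\mathcal A_\psi$ be the Fourier multiplier with symbol $-\psi$. By Hunt's theorem \cite{Hunt}, there is a unique symmetric L\'evy process $Z$ on $G_\bullet$, started at $0$, whose generator is
\begin{equation}\label{e:gen}
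\mathcal Lf(x)=\mathcal A_\psi\big[f(x\bullet\,\cdot\,)\big](0),\qquad f\in C_c^\infty(\R^d).
\end{equation}
We call $Z$ the process of $\p$. For a linear isomorphism $A:\g\to\R^d$, the process $(AY_{ts})_{s\ge0}$ is the process of the pair
\[
\p(t,A)=\Big(A[A^{-1}\cdot,A^{-1}\cdot],\ \ \xi\mapsto t\sum_{x\in N}\bar\mu(x)(1-\cos\xi\cdot Ax)\Big).
\]

\subsubsection*{The main theorems}

\begin{theo}\label{T:1}
Let $\mu$ be a symmetric generating probability measure on an infinite countable group $\Gamma$. The following are equivalent.
\begin{itemize}
\item[\rm(a)] The walk satisfies a local limit theorem.
\item[\rm(b)] The spaces $\sX_t$ converge as $t\to\infty$.
\item[\rm(c)] The group $\Gamma$ is finitely generated and virtually nilpotent, and there are linear isomorphisms $A_t:\g\to\R^d$ such that $(A_tY_{ts})_{s\ge0}$ converges in finite dimensional distributions to a process $Z$, with $Z_1$ not carried by a proper linear subspace.
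\item[\rm(d)] The group $\Gamma$ is finitely generated and virtually nilpotent, and there are linear isomorphisms $A_t:\g\to\R^d$ such that $\p(t,A_t)$ converges to a full pair $\p$.
\item[\rm(e)] The group $\Gamma$ is finitely generated and virtually nilpotent, {\rm(F)} holds, and for one (equivalently, every) adapted family, all limit points of $\p(t,A_t)$ are isomorphic.
\end{itemize}
\end{theo}

\begin{theo}\label{T:2}
Assume these conditions. A family $(A_t)$ satisfies {\rm(c)} if and only if it satisfies {\rm(d)}, and then $Z$ is the process of $\p$. Moreover, the following hold.
\begin{itemize}
\item[\rm(i)] The family $(A_t)$ is adapted, and $\p$ is unique up to isomorphism.
\item[\rm(ii)] The process $Z$ is operator-stable. That is, there is a matrix $E$ such that the maps $\lambda^E$, $\lambda>0$, are automorphisms of $G_\bullet$, $\lambda^E\to0$ as $\lambda\to0$, and $(\lambda^EZ_s)_{s\ge0}$ has the law of $(Z_{\lambda s})_{s\ge0}$.
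\item[\rm(iii)] The convergence in {\rm(c)} holds in the Skorohod space. For each $s>0$, $Z_s$ has a positive continuous density $p_s$, and
\begin{equation}\label{e:LLT}
\sup_{x\in\Gamma}\Big|\,\iota\,|\det A_t|^{-1}h_{st}(x)-p_s(A_t\pi(x))\Big|\to0 .
\end{equation}
In particular, $h_t(e)$ is regularly varying of index $-\operatorname{tr}E$.
\item[\rm(iv)] The limit of $\sX_t$ is the space $\sX(\p)$ formed by $G_\bullet$, the left-invariant metric defined by $D_\p=(1-p_1/p_1(0))^{1/2}$, and the measure $p_1\,dx$. For any limit $(M,o,m,q)$ as in Definition \ref{D:LLT}, the metric measure space generated by the pseudo-metric $(1-q/q(o,o))^{1/2}$ and the measure $q(o,\cdot)m$ is $\sX(\p)$.
\end{itemize}
\end{theo}

Parts (ii) and (iv) answer the first question. The equivalence of (c) and (d) answers the second. It is a nilpotent version, at the level of processes, of the criterion recalled in \cite[Proposition 1.1]{CKSWZ}. Condition (e) and part (i) answer the third.

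Condition (F) also has a meaning when there is no limit along all $t$.

\begin{theo}\label{T:3}
For $\Gamma$ and $\mu$ as in Theorem \ref{T:1}, the following are equivalent.
\begin{itemize}
\item[\rm(a)] The family $(\sX_t)$ is precompact and all its limit points are connected.
\item[\rm(b)] The group $\Gamma$ is finitely generated and virtually nilpotent, and {\rm(F)} holds.
\item[\rm(c)] The group $\Gamma$ is finitely generated and virtually nilpotent, and $h_t(e)\asymp1/\vol K_t$ for large $t$.
\end{itemize}
In this case every limit point of $(\sX_t)$ is a simply connected nilpotent Lie group of dimension $d$.
\end{theo}

Symmetry is used throughout, and we say nothing about walks with drift. Nor do we list the operator-stable pairs that occur for a prescribed $\Gamma$.

\subsection{Earlier results}

\subsubsection*{Limit theorems}
Central limit theorems on nilpotent groups go back to \cite{CR} and earlier work. Local limit theorems with diffusion limits are due to Alexopoulos \cite{Alex} and Hough \cite{Hough}, and to B\'enard and Breuillard \cite{BB1,BB2}, who also allow a drift. Stable laws, and their domains of attraction under automorphisms, are studied in \cite{HS}. For stable-like measures, return probabilities and Dirichlet forms are estimated in \cite{SCZ,CKSWZ1,SZ}, and limit theorems are proved in \cite{CKSWZ}. The idea that the limit group depends on $\mu$ comes from \cite{CKSWZ}. All these works start from a nilpotent or virtually nilpotent group, and from a given class of measures or of normalizations.

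\subsubsection*{Inverse theorems}
The geometric models for Theorem \ref{T:1} are the theorems of Gromov \cite{Gromov} and Pansu \cite{Pansu}; see also \cite{TT}. It is classical that polynomial decay of return probabilities on a finitely generated group forces polynomial growth \cite{VSC}. Tao \cite{Tao} describes symmetric measures with polynomial decay at one scale by means of nilprogressions, and leaves limit theorems aside. We know of no earlier result that derives the form of the limit and of the rescaling from the mere existence of a limit.

\subsubsection*{Borrowed tools}
The diffusion distance comes from \cite{BBG}. The set $\Xi_t$ follows \cite{HK,Griffin}, and convex bodies closed under brackets are relatives of the progressions of \cite{Tao,TT}. Deriving heat kernel bounds from a pseudo-Poincar\'e inequality is the method of \cite{CSC,SCZ}. The extraction of brackets in Proposition \ref{P:lin} is akin to the rearrangement arguments of \cite{DH,Hough}. Uniqueness of the limit rests on a theorem of Kivioja and Le Donne \cite{KLD}.

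\section{Scaling limits and polynomial growth}\label{S:D}

\subsection{Condition (D)}

For $f\in\ell^2(\Gamma)$, write $R_yf(x)=f(xy)$, $Pf=\sum_y\mu(y)R_yf$, and
\[
\ell_f(y)=\|R_yf-f\|_2,\qquad \sE(f)=\langle(I-P)f,f\rangle=\tfrac12\sum_y\mu(y)\ell_f(y)^2 .
\]
The function $\ell_f$ is symmetric and subadditive. By the spectral theorem, and because $\mu$ is generating,
\begin{equation}\label{e:ell}
\E\,\ell_f(X_s)^2\le2s\,\sE(f),\qquad \ell_f(\gamma)^2\le C_\gamma\,\sE(f)\quad(\gamma\in\Gamma).
\end{equation}
For $f=h_{t/2}$ we have $\langle R_xf,f\rangle=h_t(x)$ and $\sE(f)=-\partial_th_t(e)$. Since $h_t(e)$ is convex in $t$, this gives
\begin{gather}
\ell_{h_{t/2}}(x)^2=2h_t(e)D_t(x)^2,\qquad \sE(h_{t/2})\le2h_{t/2}(e)/t,\label{e:ht}\\
|h_t(xy)-h_t(x)|+|h_t(yx)-h_t(x)|\le3h_t(e)D_t(y).\label{e:cont}
\end{gather}
Consider the condition
\begin{itemize}
\item[(D)] $h_{t/2}(e)\le Ch_t(e)$ for all $t>0$.
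\end{itemize}

\begin{lem}\label{L:D}
If $(\sX_t)$ is precompact, then {\rm(D)} holds.
\end{lem}
\begin{proof}
In any metric measure space, two independent points are at distance less than $1/2$ with positive probability. In $\sX_t$ their distance has the law of $D_t(X_{2t})$. So $\P(D_t(X_{2t})<1/2)\ge c$ for large $t$, and
\[
h_{2t}(e)\ge h_{3t}(e)=\E\,h_t(X_{2t})\ge\tfrac34c\,h_t(e).
\]
For bounded $t$, use $\exp(-t)\le h_t(e)\le1$.
\end{proof}

\begin{lem}\label{L:apriori}
Assume {\rm(D)}.
\begin{itemize}
\item[\rm(i)] We have $\E D_t(X_s)^2\le Cs/t$, $\ D_t(\gamma)\le C_\gamma t^{-1/2}$ and $|\partial_tD_t(x)^2|\le C/t$.
\item[\rm(ii)] We have $\#\{D_t\le1/2\}\le2/h_t(e)$. For $0<r\le1/4$ there is $c(r)>0$ such that $\P(D_t(x^{-1}X_t)<r)\ge c(r)$ whenever $D_t(x)\le1/2$.
\item[\rm(iii)] If $D_t(x)\le1/2$, then $\ell_f(x)^2\le Ct\,\sE(f)$ for all $f\in\ell^2(\Gamma)$.
\end{itemize}
\end{lem}
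\begin{proof}
(i) The first two bounds follow from \eqref{e:ell} and \eqref{e:ht}. The operator $(I-P)\exp(-t(I-P))$ is non-negative and has constant diagonal. Hence $|\partial_th_t(x)|\le-\partial_th_t(e)\le Ch_t(e)/t$, which gives the third.

(ii) The first bound holds because $h_t\ge\frac34h_t(e)$ on $\{D_t\le1/2\}$. For $s=cr^2t$, part (i) gives $\P(D_t(X_s)<r)\ge1/2$. Since $h_s\le h_s(e)\le C_rh_t(e)$, the set $\{D_t<r\}$ has at least $1/(2C_rh_t(e))$ elements. On its left translate by $x$ we have $D_t\le3/4$, so $h_t\ge\frac7{16}h_t(e)$ there.

(iii) Let $S=\{y:\ell_f(y)\ge\ell_f(x)/2\}$. If $x=yz$, then $y\in S$ or $z\in S$. Therefore
\[
\tfrac34h_t(e)\le h_t(x)\le2h_{t/2}(e)\,\P(X_{t/2}\in S)\le Ch_t(e)\,t\,\sE(f)/\ell_f(x)^2 .\qedhere
\]
\end{proof}

\subsection{Condition (C) and chains}

The next condition covers both Theorem \ref{T:1}(b) and Theorem \ref{T:3}(a).
\begin{itemize}
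\item[(C)] Either $(\sX_t)$ converges, or it is precompact with only connected limit points.
\end{itemize}
The key point is that, under (C), a ball at one time is boundedly generated by a ball at a slightly earlier time.

\begin{pro}\label{P:chain}
Under {\rm(C)}, there are $1/4\le\eps_1<\eps\le1/2$, $\lambda_0>1$ and $k\ge1$ such that, for all large $t$ and all $\lambda\in[1,\lambda_0]$,
\begin{equation}\label{e:chain}
\{D_{\lambda t}<\eps\}\subset\{D_t<\eps_1\}^k .
\end{equation}
\end{pro}
\begin{proof}
Condition (D) holds by Lemma \ref{L:D}. For a limit point $(M,D,m)$, let $M_0$ be the set of $w\in M$ whose closed ball of radius $2r$ has mass at least $c(r)$ for all $r\in(0,1/4]$. Here $c(r)$ is from Lemma \ref{L:apriori}(ii). The set $M_0$ is totally bounded, because disjoint balls have total mass at most one.

We first choose $1/4\le\eps_1<\eps_2\le1/2$ so that, for every limit point, the following holds.
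\begin{itemize}
\item[$(*)$] Any two points of $M_0$ at distance at most $\eps_2$ are joined by a finite chain in $M$ with steps shorter than $\eps_1$.
\end{itemize}
If all limit points are connected, any choice works. If $(\sX_t)$ converges, there is only one space to consider. For $\eta>0$, call two points of $M_0$ equivalent if a chain in $M_0$ with steps shorter than $\eta$ joins them. The number of classes is finite and non-increasing in $\eta$. It is therefore constant on some interval $[\eps_1,\eps_3]\subset[1/4,1/2]$ with $\eps_1<\eps_3$. The partitions are nested, so they coincide on this interval, and any $\eps_2\in(\eps_1,\eps_3)$ gives $(*)$.

We claim that $\{D_t\le\eps_2\}\subset\{D_t<\eps_1\}^k$ for some $k$ and all large $t$. Otherwise there are $t_k\to\infty$ and $x_k$ with
\[
D_{t_k}(x_k)\le\eps_2,\qquad x_k\notin\{D_{t_k}<\eps_1\}^k .
\]
Pass to a subsequence along which $\sX_{t_k}\to(M,D,m)$. Embed all these spaces in one complete separable metric space so that the measures converge weakly.

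The ball of radius $r$ about $x_k$ has $h_{t_k}$-mass at least $c(r)$. By tightness, for each $r$ all the $x_k$ lie within distance $r$ of one compact set. So a subsequence of $(x_k)$ converges to some $w$, and $w\in M_0$ by the portmanteau theorem. In the same way, the images of $e$ converge along a further subsequence to some $w_0\in M_0$, and $D(w_0,w)\le\eps_2$.

By $(*)$, there is a chain $w_0,\dots,w_j=w$ in $M$ with steps shorter than $\eps_1$. Each $w_i$ lies in the support of $m$, so it is a limit of points of $\sX_{t_k}$. Hence $x_k\in\{D_{t_k}<\eps_1\}^j$ for large $k$ in the subsequence. As $j$ is fixed, this is a contradiction.

Finally, take $\eps\in(\eps_1,\eps_2)$. By Lemma \ref{L:apriori}(i), $D_t^2\le D_{\lambda t}^2+C\log\lambda$ for $\lambda\ge1$. Thus $\{D_{\lambda t}<\eps\}\subset\{D_t\le\eps_2\}$ when $\lambda$ is close enough to $1$.
\end{proof}

\begin{cor}\label{C:nil}
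Under {\rm(C)}, the group $\Gamma$ is finitely generated and virtually nilpotent.
\end{cor}
\begin{proof}
Fix a large $t_0$. Iterating \eqref{e:chain}, all the sets $\{D_t<\eps\}$, $t\ge t_0$, lie in the subgroup generated by the finite set $\{D_{t_0}<\eps\}$. They exhaust $\Gamma$ by Lemma \ref{L:apriori}(i), so $\Gamma$ is finitely generated. By the same lemma, the word ball of radius $c\sqrt t$ lies in $\{D_t\le1/2\}$. For $t\ge1$ this set has at most $2/h_t(e)\le Ct^C$ elements. So $\Gamma$ has polynomial growth, and Gromov's theorem \cite{Gromov} applies.
\end{proof}

\section{Convex bodies and condition (F)}\label{S:K}

From now on, whenever $\Gamma$ is finitely generated and virtually nilpotent, we use the notation of Subsection \ref{S:res}.

\subsection{Passing to the subgroup $N$}

For $f\in\ell^2(N)$, let $\sE_N(f)=\frac12\sum_y\bar\mu(y)\|R_yf-f\|_2^2$. For $\gamma\in T$, let $\kappa_\gamma$ be the law of the first point of $N$ visited by the walk started at $\gamma$. The harmonic extension of $f$ is
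\[
\tilde f(n\gamma)=\sum_{y\in N}f(ny)\kappa_\gamma(y).
\]
It lies in $\ell^2(\Gamma)$. The function $(I-P)\tilde f$ vanishes off $N$ and equals $f-\iota\sum_y\bar\mu(y)R_yf$ on $N$. Hence
\begin{equation}\label{e:ext}
\tilde f|_N=f,\qquad \|\tilde f\|_1\le\iota\|f\|_1,\qquad \sE(\tilde f)=\iota\,\sE_N(f).
\end{equation}
If $g\in\ell^2(\Gamma)$ and $f=g|_N$, then $g-\tilde f$ vanishes on $N$, so it is $\sE$-orthogonal to $\tilde f$. Thus $\iota\,\sE_N(g|_N)\le\sE(g)$. Applying this to $\iota$ left translates of $g$, one for each left coset of $N$, gives
\begin{equation}\label{e:res}
\sum_{y\in N}\bar\mu(y)\ell_g(y)^2\le2\sE(g).
\end{equation}

\subsection{Lie bodies}

A \emph{Lie body} is a compact symmetric convex set $L\subset\g$ with non-empty interior such that $[x,y]\in L$ for all $x,y\in L$. Let $|\cdot|_L$ be the norm with unit ball $L$, and set
\[
J(L)=\sum_{x\in N}\bar\mu(x)\min(1,|x|_L^2).
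\]
By the Campbell--Hausdorff formula, the product $*$ is Lipschitz for $|\cdot|_L$ on $RL\times RL$, with a constant depending only on $d$ and $R$. In particular, the $k$-fold product set satisfies $L^{*k}\subset C_kL$, with $C_k$ depending only on $d$ and $k$. Note also that $\langle RS\rangle\subset R^d\langle S\rangle$ for $R\ge1$. We write $|\cdot|_t=|\cdot|_{K_t}$.

\begin{lem}\label{L:K}
For large $t$, the following hold.
\begin{itemize}
\item[\rm(i)] The sets $K_t$ are Lie bodies. They increase with $t$, and $|x|_t\to0$ for every $x\in\g$.
\item[\rm(ii)] We have $tJ(K_t)\le d^2$. If $L$ is a Lie body with $tJ(L)\le1$, then $K_t\subset L$.
\item[\rm(iii)] For each $r>0$, $\#(N\cap rK_t)\sim r^d\vol K_t$ as $t\to\infty$. If $(A_t)$ is adapted and $\varphi\in C_c(\R^d)$, then $|\det A_t|\sum_{x\in N}\varphi(A_tx)\to\int\varphi$.
\end{itemize}
\end{lem}
\begin{proof}
(i) Let $W$ be the linear span of the support of $\bar\mu$. It generates the Lie algebra $\g$, because a lattice lies in no proper connected subgroup. We have $K_t^0\subset W$, and we may regard $\Xi_t$ as a closed subset of $W^*$. It decreases with $t$ and is a neighborhood of $0$, by dominated convergence. Testing on a basis of $W$ contained in the support shows that $\Xi_t$ has diameter $O(t^{-1/2})$. So the compact sets $K_t^0$ increase to $W$, and (i) follows.

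(ii) Choose a basis $(\xi_i)$ of $W^*$ in $\Xi_t$ whose determinant has maximal absolute value. By Cramer's rule, every element of $\Xi_t$ has coordinates in $[-1,1]$ in this basis. So $|x|_t\le\sum_i|\xi_i(x)|$ on $W$, and
\[
\min(1,|x|_t^2)\le d\sum_i\min(1,\xi_i(x)^2).
\]
This gives the first claim. If $tJ(L)\le1$, every $\xi$ with $|\xi|\le1$ on $L$ belongs to $\Xi_t$. By duality $K_t^0\subset L$, and so $K_t\subset L$.

(iii) Let $\Omega$ be a bounded fundamental domain for $N$ containing $0$. The tiles $x*\Omega$, $x\in N$, have volume one. For each $R$, those that meet $RK_t$ have $|\cdot|_t$-diameter tending to zero uniformly, by (i) and the Lipschitz property. Both claims follow.
\end{proof}

If $K\subset K'$ are symmetric convex bodies and $x\in K'$, then $\vol K'\ge c_d|x|_K\vol K$. Hence (F) is equivalent to $K_{2t}\subset CK_t$ for large $t$.

\begin{lem}\label{L:low}
Let $f_t(x)=(1-|x|_t)_+$ for $x\in N$. For large $t$,
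\[
\sE_N(f_t)\le C\|f_t\|_2^2/t\qquad\text{and}\qquad h_t(e)\ge h_{2t}(e)\ge c/\vol K_t .
\]
\end{lem}
\begin{proof}
By Lemma \ref{L:K}(iii), $\|f_t\|_1\asymp\|f_t\|_2^2\asymp\vol K_t$. If $|y|_t\le1$, the function $R_yf_t-f_t$ is supported in $K_t^{*2}$ and bounded by $C|y|_t$. Thus
\[
\|R_yf_t-f_t\|_2^2\le C\min(1,|y|_t^2)\|f_t\|_2^2\qquad\text{for all }y\in N,
\]
and Lemma \ref{L:K}(ii) gives the first bound. For $g=\tilde f_t$, Jensen's inequality for the spectral measure gives
\[
h_{2t}(e)\|g\|_1^2\ge\langle\exp(-2t(I-P))g,g\rangle\ge\|g\|_2^2\exp\big(-2t\,\sE(g)/\|g\|_2^2\big).
\]
Now use \eqref{e:ext}.
\end{proof}

\subsection{Condition (C) implies condition (F)}

\begin{pro}\label{P:CF}
Under {\rm(C)}, condition {\rm(F)} holds.
\end{pro}
\begin{proof}
Corollary \ref{C:nil} applies, and (D) holds. With $\eps$ as in Proposition \ref{P:chain}, set
\[
U_t=\{x\in N:D_t(x)<\eps\},\qquad L_t=\langle U_t\rangle .
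\]
The set $U_t$ is finite, and it spans $\g$ for large $t$. So $L_t$ is a Lie body. We prove three inclusions for large $t$.

\emph{First, $L_{\lambda t}\subset C_\lambda L_t$ for each $\lambda\ge1$.} Let $\lambda\le\lambda_0$ and $x\in U_{\lambda t}$. By \eqref{e:chain}, a chain of $k$ steps with $D_t<\eps_1$ joins $e$ to $x$ in $\Gamma$. Apply $\pi$ to its points. Each step grows by at most $2\max_TD_t$, which tends to zero. Hence $U_{\lambda t}\subset U_t^{*k}\subset C_kL_t$, and $L_{\lambda t}\subset C_k^dL_t$. Larger values of $\lambda$ follow by iteration.

\emph{Second, $K_{ct}\subset L_t$ for some $c\in(0,1]$.} If $x\in N$ and $jD_t(x)<\eps$ for an integer $j\ge1$, then $jx=x^j\in U_t$, so $|x|_{L_t}\le1/j$. Taking the largest such $j$, when there is one, we get
\[
\min(1,|x|_{L_t})\le2D_t(x)/\eps\qquad(x\in N).
\]
By \eqref{e:res} with $g=h_{t/2}$, together with \eqref{e:ht} and (D), it follows that $J(L_t)\le C/t$. Apply Lemma \ref{L:K}(ii).

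\emph{Third, $L_t\subset CK_{\lambda t}$ for some $\lambda\ge1$.} Let $x\in U_t$ and $f=f_{\lambda t}$. By Lemma \ref{L:apriori}(iii), \eqref{e:ext} and Lemma \ref{L:low},
\[
\|R_xf-f\|_2^2\le\ell_{\tilde f}(x)^2\le Ct\,\sE(\tilde f)\le C\lambda^{-1}\|f\|_2^2 ,
\]
with $C$ independent of $\lambda$. Fix $\lambda>C$. Then the supports of $f$ and $R_xf$ meet, so $x\in K_{\lambda t}^{*2}\subset C_2K_{\lambda t}$. Hence $L_t\subset C_2^dK_{\lambda t}$.

With this $\lambda$, the three inclusions give $K_{2\lambda t}\subset L_{2\lambda t/c}\subset CL_t\subset C'K_{\lambda t}$.
\end{proof}

\section{L\'evy pairs and weak convergence}\label{S:weak}

In this section and the next, $\Gamma$ is finitely generated and virtually nilpotent. We write $\p(t,A_t)=(b_t,\psi_t)$. We will use the elementary inequalities
\begin{equation}\label{e:cos}
\tfrac12(1-\cos u)\le\min(1,u^2)\le C_0\int_0^1(1-\cos su)\,ds .
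\end{equation}
The square root of a symmetric L\'evy exponent is subadditive. So, by the Arzel\`a--Ascoli theorem and L\'evy's continuity theorem, $\p(t,A_t)$ is precompact if and only if
\begin{equation}\label{e:prec}
\limsup_{t\to\infty}\|b_t\|<\infty\qquad\text{and}\qquad\lim_{r\to0}\limsup_{t\to\infty}\sup_{|\xi|\le r}\psi_t(\xi)=0 .
\end{equation}

\subsection{Convergence of the processes}

\begin{lem}\label{L:conv}
If $\p_k\to\p$, then the process of $\p_k$ converges in law to the process of $\p$ in the Skorohod space.
\end{lem}
\begin{proof}
The space $C_c^\infty$ is a core for the generator, on $C_0$, of a L\'evy process on a Lie group; see \cite{Duflo} and \cite[Section 2.0]{HS}. Uniform convergence of Feller generators on a core implies convergence in the Skorohod space \cite[Theorem 19.25]{Kal}. So it suffices to show that $\mathcal L_kf\to\mathcal Lf$ uniformly for $f\in C_c^\infty(\R^d)$.

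Suppose $x_k\to x$. The functions $f(x_k\bullet_k\cdot)$ have a common compact support and converge with all derivatives to $f(x\bullet\cdot)$. Also $\psi_k(\xi)\le C(1+|\xi|^2)$, by subadditivity. Fourier inversion and dominated convergence give $\mathcal L_kf(x_k)\to\mathcal Lf(x)$.

Suppose $|x_k|\to\infty$. Then $f(x_k\bullet_k\cdot)$ is supported outside $B(R_k)$, with $R_k\to\infty$. Thus $|\mathcal L_kf(x_k)|\le\|f\|_\infty\,\nu_k(\R^d\setminus B(R_k))$, which tends to zero by \eqref{e:cos}. Since $\mathcal Lf\in C_0$, the two cases together give uniform convergence.
\end{proof}

\subsection{Adapted families}

\begin{pro}\label{P:adm}
For linear isomorphisms $A_t:\g\to\R^d$, the following are equivalent.
\begin{itemize}
\item[\rm(i)] Condition {\rm(F)} holds and $(A_t)$ is adapted.
\item[\rm(ii)] The family $\p(t,A_t)$ is precompact and all its limit points are full.
\end{itemize}
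In this case, for every limit point $(b,\psi)$ and every proper subalgebra $\h$ of $(\R^d,b)$, the function $\psi$ is unbounded on $\h^\perp$.
\end{pro}
\begin{proof}
By \eqref{e:cos} and Lemma \ref{L:K}(ii),
\begin{equation}\label{e:psiK}
\psi_t(\xi)\le2d^2/\lambda\qquad\text{whenever }|\xi\cdot y|\le1\text{ for all }y\in A_tK_{\lambda t}.
\end{equation}

Assume (i). The brackets $b_t$ are bounded, because $K_t$ is a Lie body. By (F), the sets $A_tK_{\lambda t}$ are bounded for each $\lambda$. So \eqref{e:psiK} gives \eqref{e:prec}.

Let $(b_t,\psi_t)\to(b,\psi)$ along a sequence, and let $\h$ be a subalgebra with $\psi\le C_1$ on $\h^\perp$. Fix $\lambda>0$ with $\lambda C_0C_1<1$. By \eqref{e:cos}, for each $\xi\in\h^\perp$ the form $x\mapsto\xi\cdot A_tx$ eventually lies in $\Xi_{\lambda t}$. Since $\h^\perp$ is a linear subspace, all limit points of the bounded sets $A_tK^0_{\lambda t}$ lie in $\h$. Since $b_t\to b$, the same is true of $A_tK_{\lambda t}$. But these sets contain a fixed ball, by (F). So $\h=\R^d$. This proves (ii) and the last assertion.

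Assume (ii), and fix $\lambda>0$. By \eqref{e:prec} and \eqref{e:cos}, there is $r>0$ such that, for large $t$, the form $x\mapsto\xi\cdot A_tx$ lies in $\Xi_{\lambda t}$ whenever $|\xi|\le r$. So $A_tK^0_{\lambda t}\subset B(1/r)$. As the brackets are bounded,
\begin{equation}\label{e:bdd}
A_tK_{\lambda t}\subset B(C_\lambda)\qquad\text{for large }t.
\end{equation}

We claim that $A_tK_{\lambda t}\supset B(c)$ for some $\lambda,c>0$ and all large $t$. Otherwise there are $t_k\to\infty$ and unit vectors $\xi_k$ with $|\xi_k\cdot y|\le1/k$ on $A_{t_k}K_{kt_k}$. Pass to a subsequence along which $\xi_k\to\xi_\infty$, the pairs converge to $(b,\psi)$, and, for every integer $j\ge1$, the sets $A_{t_k}K_{jt_k}$ converge in the Hausdorff metric to some $\mathcal K_j$.

The sets $\mathcal K_j$ increase with $j$ and are closed under $b$. So their linear span $\h$ is a subalgebra. It is proper, because $\xi_\infty\perp\h$. If $\xi\perp\h$, then \eqref{e:psiK} gives $\psi(\xi)\le2d^2/j$ for every $j$. This contradicts fullness and proves the claim.

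The claim and \eqref{e:bdd} give $K_{2\lambda t}\subset CK_{\lambda t}$, which is (F). By (F), the bodies $K_t$ and $K_{\lambda t}$ are comparable, so $(A_t)$ is adapted.
\end{proof}

\begin{lem}\label{L:supp}
Let $Z$ be the process of a limit point as in Proposition \ref{P:adm}. Then the law of $Z_s$ has full support for every $s>0$.
\end{lem}
\begin{proof}
Let $S_s$ be the support. It is symmetric, and $S_{s+r}$ is the closure of $S_s\bullet S_r$. So $0\in S_s$, and $S_s$ increases with $s$.

Let $x\notin S_s$. Choose non-negative bump functions $f$ near $x$ and $g$ near $0$ such that $\varphi(y)=\int f(z\bullet y)g(z)\,dz$ is positive at $x$ and vanishes on $S_s$. The function $r\mapsto\E\varphi(Z_r)$ is a matrix coefficient of a self-adjoint contraction semigroup on $L^2(G_\bullet)$, so it is analytic on $(0,\infty)$. It vanishes for $r\le s$, hence for all $r$. Thus $S_s$ does not depend on $s$, and it is a closed subgroup $H$.

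Let $\h$ be the Lie algebra of $H$, and choose $r_0$ with $H\cap B(2r_0)=\h\cap B(2r_0)$. Let $\chi\ge0$ be a smooth radial function that is supported in $B(2r_0)$ and equals $1$ on $B(r_0)$. For $\xi\perp\h$, the function $f(x)=\chi(x)(\xi\cdot x)^2$ vanishes on $H$. So
\[
0=\mathcal Lf(0)=Q(\xi)+\int f\,d\nu .
\]
Hence $\psi\le2\nu(\R^d\setminus B(r_0))$ on $\h^\perp$, and $\h=\R^d$ by Proposition \ref{P:adm}.
\end{proof}

\section{Local limit theorem along subsequences}\label{S:LLT}

In this section we assume (F) and fix an adapted family $(A_t)$.

\subsection{From $Y$ to $X$}

\begin{lem}\label{L:X}
Suppose that $\p(t,A_t)\to\p$ along a sequence, and let $Z$ be the process of $\p$. Then, for each $s>0$, $A_t\pi(X_{st})$ converges in law to $Z_s$ along this sequence.
\end{lem}
\begin{proof}
Let $l_r$ be the time spent by $X$ in $N$ up to time $r$. We realize $Y$ as $X$ time-changed by the right-continuous inverse of $\iota\,l$. The chain $NX_r$ on the finite set $N\backslash\Gamma$ is irreducible and symmetric, so $\iota\,l_r/r\to1$ almost surely.

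Let $u=\iota\,l_{st}$. Then $Y_u$ is the first point of $N$ visited by $X$ at or after time $st$. By the Markov property, $Y_u=\pi(X_{st})*w$, where the law of $w$ is a mixture of the finitely many measures $\kappa_\gamma$. So $A_tw\to0$ in probability, by Lemma \ref{L:K}(i). Since $u/t\to s$ and $Z$ is almost surely continuous at $s$, Lemma \ref{L:conv} shows that $A_tY_u$ converges in law to $Z_s$. The claim follows because the brackets converge.
\end{proof}

\subsection{A pseudo-Poincar\'e inequality}

\begin{pro}\label{P:PP}
For large $t$, we have
\begin{equation}\label{e:PP}
\ell_f(x)^2\le Ct\,\sE(f)\qquad\text{for all }f\in\ell^2(\Gamma)\text{ and }x\in N\cap K_t .
\end{equation}
Moreover, $h_t(e)\asymp1/\vol K_t$ for large $t$. In particular, {\rm(D)} holds.
\end{pro}
\begin{proof}
There are $c_0>0$ and $t_0$ such that
\begin{equation}\label{e:hit}
\P\big(\pi(X_t)^{-1}x\in K_{t/2}\big)\ge c_0\qquad\text{for }t\ge t_0,\ x\in N\cap K_t .
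\end{equation}
Indeed, suppose these probabilities tend to zero along a sequence $(t,x_t)$. Pass to a subsequence along which the pairs converge and $A_tx_t\to z$. By Lemma \ref{L:X}, $A_t(\pi(X_t)^{-1}x_t)$ converges in law to $(-Z_1)\bullet z$. By (F), the sets $A_tK_{t/2}$ contain a fixed ball. This contradicts Lemma \ref{L:supp}.

Let $\sE(f)\le1$, and set $\Lambda(t)=\max_{N\cap K_t}\ell_f$. By \eqref{e:ell},
\[
\P\big(\ell_f(X_t)^2>4t/c_0\big)\le c_0/2 .
\]
Together with \eqref{e:hit}, this shows that for each $x\in N\cap K_t$ there is $y\in\Gamma$ with $\ell_f(y)\le C\sqrt t$ and $\pi(y)^{-1}x\in K_{t/2}$. Since $\ell_f(\pi(y))\le\ell_f(y)+C$, we obtain
\[
\Lambda(t)\le C\sqrt t+\Lambda(t/2)\qquad(t\ge t_0).
\]
Also $\Lambda(t_0)\le C$ by \eqref{e:ell}, because $N\cap K_{t_0}$ is finite. Summing over dyadic scales gives $\Lambda(t)\le C\sqrt t$, which is \eqref{e:PP}.

Let $\delta\in(0,1)$. Apply \eqref{e:PP} at time $\delta t$ to $f=h_{t/2}$. By \eqref{e:ht}, for $t\ge t_0/\delta$,
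\begin{equation}\label{e:hol}
h_t(e)-h_t(x)\le C\delta\,h_{t/2}(e)\qquad(x\in N\cap K_{\delta t}),
\end{equation}
with $C$ independent of $\delta$. Some such $x$ satisfies $h_t(x)\le1/\#(N\cap K_{\delta t})\le C_\delta/\vol K_t$. So, by (F), the function $u(t)=h_t(e)\vol K_t$ satisfies
\[
u(t)\le C_\delta+C\delta\,u(t/2)
\]
for large $t$. Choosing $C\delta\le1/2$ shows that $u$ is bounded. The lower bound is in Lemma \ref{L:low}.
\end{proof}

\subsection{Statement and proof of the local theorem}

\begin{pro}\label{P:LLT}
Suppose that $\p(t,A_t)\to\p$ along a sequence. Then, for each $s>0$, $Z_s$ has a positive density $p_s\in C_0(\R^d)$, and \eqref{e:LLT} holds along this sequence. Definition \ref{D:LLT} is satisfied along this sequence with $M=\R^d$, Lebesgue measure, $o=0$ and
\[
\phi_t=A_t\circ\pi,\qquad v_t=\iota/|\det A_t|,\qquad q(x,y)=p_1((-x)\bullet y).
\]
\end{pro}
\begin{proof}
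Let $g_t=v_th_{st}$. Since $v_t\asymp\vol K_t$, these functions are uniformly bounded by Proposition \ref{P:PP}. By \eqref{e:cont} and Lemma \ref{L:apriori}(i),
\begin{equation}\label{e:coset}
\sup_{x\in\Gamma}\ \max_{\gamma,\gamma'\in T}|g_t(\gamma^{-1}x\gamma')-g_t(x)|\to0 .
\end{equation}
By \eqref{e:hol} and (D), $D_{st}^2\le C\delta$ on $N\cap K_{\delta st}$ for large $t$. By (F), $A_tK_{\delta st}$ contains a ball whose radius depends only on $\delta$ and $s$. So \eqref{e:cont} shows that the functions $A_tx\mapsto g_t(x)$ on $A_tN$ are asymptotically equicontinuous on bounded sets.

The sets $A_tN$ become dense. By the Arzel\`a--Ascoli argument, every subsequence has a further subsequence along which these functions converge locally uniformly to a bounded continuous function $p$. For $\varphi\in C_c(\R^d)$, \eqref{e:coset} and Lemma \ref{L:K}(iii) give
\[
\E\,\varphi(A_t\pi(X_{st}))=|\det A_t|\sum_{x\in N}\varphi(A_tx)\big(g_t(x)+o(1)\big)\to\int\varphi\,p .
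\]
By Lemma \ref{L:X}, $p$ is a density of $Z_s$. So $p=p_s$ does not depend on the subsequence.

For $x\in N$, we have $h_{st}(x)=\sum_yh_{st/2}(y)h_{st/2}(x^{-1}y)$ and $\pi(x^{-1}y)=x^{-1}\pi(y)$. If $x\notin(RK_t)^{*2}$, then one of $\pi(y)$ and $\pi(x^{-1}y)$ lies outside $RK_t$. Hence
\[
g_t(x)\le2v_th_{st/2}(e)\,\P\big(\pi(X_{st/2})\notin RK_t\big).
\]
By Lemma \ref{L:X}, the right side is uniformly small for large $R$. This proves that $p_s\in C_0$ and, with \eqref{e:coset}, that \eqref{e:LLT} holds.

The set $\{p_{s/2}>0\}$ is open, and it is dense by Lemma \ref{L:supp}. So $p_s$, which is the convolution of $p_{s/2}$ with itself, is positive everywhere.

Finally, take $s=1$. By \eqref{e:coset}, $g_t(x^{-1}y)=g_t(\pi(x)^{-1}\pi(y))+o(1)$ uniformly. The last assertion follows from \eqref{e:LLT}, the convergence of the brackets, and Lemma \ref{L:K}(iii).
\end{proof}

\section{Identification of the limit and proofs of the main results}\label{S:id}

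\subsection{The limit space determines the pair}

The first lemma holds for any countable group, and also along a sequence of times.

\begin{lem}\label{L:ab}
Suppose that Definition \ref{D:LLT} is satisfied. Then $q(o,o)>0$, and $D=(1-q/q(o,o))^{1/2}$ is a continuous pseudo-metric on the support of $m$. The spaces $\sX_t$ converge to the metric measure space generated by $D$ and $q(o,\cdot)m$.
\end{lem}
\begin{proof}
We have $v_th_t(e)\to q(o,o)$. Every point $w$ of the support of $m$ is a limit of points $\phi_t(x_t)$. So $q(o,w)\le q(o,o)$, which forces $q(o,o)>0$. For two such points, $D(w,w')=\lim D_t(x_t^{-1}x_t')$, so $D$ is a pseudo-metric.

The laws of $\phi_t(X_t)$ converge vaguely to the probability measure $q(o,\cdot)m$, hence weakly. For independent copies $X^1_t,\dots,X^n_t$ of $X_t$, it follows that
\[
D_t\big((X_t^i)^{-1}X_t^j\big)^2-1+q\big(\phi_t(X_t^i),\phi_t(X_t^j)\big)/q(o,o)\to0
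\]
in probability. So the distance matrices converge in law.
\end{proof}

Let $\p$ be a limit point as in Proposition \ref{P:LLT}. The function $D_\p$ is continuous, symmetric and subadditive. Its sublevel sets below level $1$ are compact, because $p_1\in C_0$. Its zero set is therefore a compact subgroup of $G_\bullet$, hence trivial. So $D_\p$ defines a complete left-invariant metric that induces the usual topology. By Proposition \ref{P:LLT} and Lemma \ref{L:ab},
\begin{equation}\label{e:Xp}
\p(t_k,A_{t_k})\to\p\quad\Longrightarrow\quad\sX_{t_k}\to\sX(\p).
\end{equation}

\begin{lem}\label{L:rig}
Let $\p,\p'$ be two such pairs, and let $\Phi:\sX(\p)\to\sX(\p')$ be a bijective isometry with $\Phi(0)=0$. Then $\Phi$ is linear and maps $\p$ to $\p'$.
\end{lem}
\begin{proof}
We use \cite[Theorem 1.2]{KLD}. It states that a bijective isometry between connected nilpotent Lie groups, each with a left-invariant metric inducing its topology, is a group isomorphism composed with a left translation. So $\Phi$ is an isomorphism of Lie groups. In exponential coordinates it is linear and maps $b$ to $b'$.

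Since $\Phi$ is an isometry, $p_1'\circ\Phi$ is a multiple of $p_1$. Hence $\Phi(Z_1)$ has the law of $Z_1'$. The transition operators of $\Phi(Z)$ and of $Z'$ are self-adjoint semigroups on the same $L^2$ space, and they agree at time $1$. By uniqueness of non-negative roots they agree at all times. By \eqref{e:gen}, the exponents correspond under $\Phi$.
\end{proof}

\subsection{Weak convergence forces convergence of the pairs}

\begin{pro}\label{P:lin}
If $(A_t)$ satisfies {\rm(c)} of Theorem \ref{T:1}, then $\p(t,A_t)$ converges to a full pair whose process is $Z$.
\end{pro}
\begin{proof}
Write $*_t$ for the product defined by $b_t$.

\emph{Step 1: the brackets are bounded.} We show, by descending induction on $k\ge2$, that all $k$-fold brackets formed with $b_t$ are bounded as multilinear maps for large $t$. They vanish for $k>d$.

Let $H_k^t$ be the multilinear part of $x_1*_t\cdots*_tx_k$. Let $V_1,\dots,V_k$ be independent copies of $A_tY_t$. For any signs $\sigma_i$, the product $\sigma_1V_1*_t\cdots*_t\sigma_kV_k$ has the law of $A_tY_{kt}$, so it is tight. Multiply it by $\sigma_1\cdots\sigma_k$ and average over the signs. Only the terms that are odd in every variable survive. These are $H_k^t(V_1,\dots,V_k)$ and brackets of length greater than $k$. The latter are tight by induction, so $H_k^t(V_1,\dots,V_k)$ is tight.

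Suppose $\|H_k^t\|\to\infty$ along a sequence. Then any limit point of $H_k^t/\|H_k^t\|$ is a non-zero multilinear map that vanishes almost surely on $k$ independent copies of $Z_1$. This is impossible, because the support of $Z_1$ spans $\R^d$. So $H_k^t$ is bounded.

Let $\hat x$ be the left-invariant vector field associated with $x$. Then $H_k^t(x_1,\dots,x_k)$ is the value at $0$ of $\hat x_1\cdots\hat x_k$ applied to the identity map of $\R^d$. Expand a $k$-fold bracket of the $\hat x_i$ as a signed sum of products, and apply it to the identity map. This expresses the corresponding bracket of the $x_i$ as a signed sum of values of $H_k^t$ at permuted arguments, and completes the induction.

\emph{Step 2: an inverse estimate.} There are $\eta,C>0$, depending only on $d$, such that for every Lie body $L$ and every $u>0$,
\begin{equation}\label{e:inv}
\P(Y_u\in L)\ge1-\eta\quad\Longrightarrow\quad uJ(L)\le C .
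\end{equation}
To see this, work in $L^2(G)$. Let $f$ be the indicator of $L^{*2}$, and let $g(x)=\E f(x*Y_u)$. If $\eta\le1/2$, then $g\ge1/2$ on $L$, so $\|g\|_2\ge c_d\|f\|_2$. Outside $L^{*3}$, only the event $Y_u\notin L$ contributes to $g$. So the restriction of $g$ to the complement of $L^{*3}$ has norm at most $\eta\|f\|_2$, which is at most $\|g\|_2/10$ for small $\eta$.

It follows that $\|R_yg-g\|_2\ge\|g\|_2$ for $y\notin L^{*6}$, in particular for $|y|_L>C_6$. Apply this to the least power $jy$ with $j|y|_L>C_6$, and use subadditivity. We get
\[
\|R_yg-g\|_2\ge c_d\min(1,|y|_L)\|g\|_2\qquad\text{for all }y\in G.
\]
On the other hand, the spectral theorem gives $\sum_y\bar\mu(y)\|R_yg-g\|_2^2\le\|f\|_2^2/u$. This proves \eqref{e:inv}.

\emph{Step 3: precompactness.} Given $\lambda\ge1$, choose $r$ with $\P(A_tY_{\lambda t}\in B(r))\ge1-\eta$ for large $t$. Let $L=\langle A_t^{-1}B(r)\rangle$. By Step 1, $A_tL\subset B(R_\lambda)$ for large $t$. For $|\xi|\le1/R_\lambda$, \eqref{e:cos} and \eqref{e:inv} give
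\[
\psi_t(\xi)\le2tJ(L)\le2C/\lambda .
\]
So \eqref{e:prec} holds.

\emph{Step 4: uniqueness.} By Lemma \ref{L:conv}, the process of each limit point $\p$ has the finite dimensional distributions of $Z$. If $\p$ were not full, this process would live on a proper subalgebra. So every limit point is full, and Propositions \ref{P:adm} and \ref{P:LLT} apply.

The vector $(Z_1,Z_2)$ has the positive continuous density $p_1(x)p_1((-x)\bullet y)$. This density determines the metric of $\sX(\p)$. Lemma \ref{L:rig}, with $\Phi$ the identity, shows that there is only one limit point.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{T:1}]
Lemma \ref{L:ab} shows that (a) implies (b).

Assume (b). By Corollary \ref{C:nil} and Proposition \ref{P:CF}, $\Gamma$ is finitely generated and virtually nilpotent, and (F) holds. Let $(A_t)$ be any adapted family. By \eqref{e:Xp}, any two limit points $\p,\p'$ of $\p(t,A_t)$ give isometric spaces $\sX(\p)$ and $\sX(\p')$. After composing the isometry with a left translation, Lemma \ref{L:rig} shows that $\p$ and $\p'$ are isomorphic. This is (e).

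Assume (e) for one adapted family. By Proposition \ref{P:adm}, $\p(t,A_t)$ is precompact with full limit points. Fix one of them, $\p$, and a metric for the topology on pairs. Every sequence of times has a subsequence along which $\p(t,A_t)\to\Theta^{-1}\p$ for some $\Theta\in GL_d(\R)$. Then $\p(t,\Theta A_t)\to\p$ along that subsequence. So the distance from $\p$ to the orbit of $\p(t,A_t)$ tends to zero as $t\to\infty$. We can therefore choose $\Theta_t\in GL_d(\R)$ with $\p(t,\Theta_tA_t)\to\p$, which is (d).

Assume (d). By Proposition \ref{P:adm}, (F) holds and $(A_t)$ is adapted. Proposition \ref{P:LLT} gives (a). Together with Lemma \ref{L:conv}, it also gives (c). Finally, (c) implies (d) by Proposition \ref{P:lin}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:2}]
The equivalence of (c) and (d) for a given family was just proved. Part (iv) follows from \eqref{e:Xp} and Lemma \ref{L:ab}. Part (i) follows from Proposition \ref{P:adm}, part (iv) and Lemma \ref{L:rig}.

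For (ii), fix $\lambda>0$. The maps $A_tA_{\lambda t}^{-1}$ and their inverses are bounded, by (i) and (F). They send $\p(\lambda t,A_{\lambda t})$ to $(b_t,\lambda\psi_t)$. So any of their limit points sends $(b,\psi)$ to $(b,\lambda\psi)$. The set
\[
\{(\Theta,\lambda)\in GL_d(\R)\times(0,\infty):\ \Theta\cdot(b,\psi)=(b,\lambda\psi)\}
\]
is thus a closed subgroup that projects onto $(0,\infty)$. It is a Lie group with countably many components, so the differential of the projection is onto. Hence it contains a one-parameter subgroup $(\lambda^E,\lambda)$.

The maps $\lambda^E$ preserve $b$, and $(\lambda^EZ_s)_s$ has the law of $(Z_{\lambda s})_s$. As $\lambda\to0$, we have $Z_\lambda\to0$ in probability. Since $Z_1$ has a density, this forces $\lambda^E\to0$.

Part (iii) follows from Lemma \ref{L:conv} and Proposition \ref{P:LLT}. In particular, $h_{st}(e)/h_t(e)\to p_s(0)/p_1(0)=s^{-\operatorname{tr}E}$.
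\end{proof}

\begin{proof}[Proof of Theorem \ref{T:3}]
Corollary \ref{C:nil} and Proposition \ref{P:CF} show that (a) implies (b). Under (b), Proposition \ref{P:adm} and \eqref{e:Xp} give (a) and the last assertion, and Proposition \ref{P:PP} gives (c). Under (c), Lemma \ref{L:low} gives $\vol K_{2t}\le C/h_{2t}(e)\le C'\vol K_t$, which is (F).
\end{proof}

\section{Discrete time and examples}\label{S:comp}

\subsection{Discrete time}

\begin{pro}\label{P:disc}
Suppose that $\mu^{(j)}(e)>0$ for some odd $j$. Then Definition \ref{D:LLT} holds for $h_t$ if and only if it holds for $\mu^{([t])}$, with the same data. In that case \eqref{e:LLT} holds with $\mu^{([st])}$ in place of $h_{st}$.
\end{pro}
\begin{proof}
We have $P^j\ge(2\mu^{(j)}(e)-1)I$, so the spectrum of $P$ lies in $[-\rho,1]$ for some $\rho<1$. For $z$ in this interval, $n\ge1$ and $t\ge1$,
\begin{gather*}
z^{2n}\le\exp(-cn(1-z)),\qquad \exp(-4n(1-z))\le z^{2n}+\exp(-2n),\\
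|z^{[t]}-\exp(-t(1-z))|\le Ct^{-1}\exp(-ct(1-z)).
\end{gather*}
By the spectral theorem, the last inequality gives $\sup_x|\mu^{([t])}(x)-h_t(x)|\le Ch_{ct}(e)/t$. Under (D) this is $O(h_t(e)/t)$, and all the claims follow. So it suffices to derive (D) from either form of the local limit theorem.

For $h_t$, this is Lemmas \ref{L:ab} and \ref{L:D}. For $\mu^{([t])}$, the proofs of these two lemmas apply along even times $n$, and give $\mu^{(3n)}(e)\ge c\mu^{(n)}(e)$. The non-increasing sequence $\mu^{(2n)}(e)$ is thus doubling, and decays at most polynomially. The first two inequalities then give $h_n(e)\asymp\mu^{(2n)}(e)$, which proves (D).
\end{proof}

\subsection{Examples}\label{S:ex}

\noindent\textbf{Example \ref{ex:H}} (revisited).
Use the basis of $\g$ given by the logarithms of $e_1,e_2,e_3$, again denoted $e_i$. The set $\Xi_t$ is contained in the box $\{\xi:a_i(t)|\xi(e_i)|\le1\text{ for }i=1,2,3\}$ and contains the axes of this box. So $K_t^0$ is comparable to the box with half-sides $a_1,a_2,a_3$. Consequently $K_t$ is comparable to the box with half-sides $a_1,a_2,a$, and $A_t=\operatorname{diag}(1/a_1,1/a_2,1/a)$ is adapted.

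Condition (F) holds exactly when $a_1$, $a_2$ and $a$ are doubling, and then $h_t(e)\asymp1/(a_1a_2a)$. The rescaled bracket is
\[
b_t(e_1,e_2)=\frac{a_1a_2}{a}\,e_3 .
\]
Suppose that $a_3/(a_1a_2)$ is unbounded but does not tend to infinity. Then either (F) fails, or $\p(t,A_t)$ has both an abelian and a non-abelian limit point. In both cases, Theorem \ref{T:1} rules out every local limit theorem.

\begin{exa}
Let $\Gamma$ be any infinite finitely generated virtually nilpotent group. Suppose that $\bar\mu$ satisfies the condition of Griffin type \cite{Griffin}
\[
\bar\mu(\{x:|\xi(x)|>1\})\le C\sum_{x:\,|\xi(x)|\le1}\bar\mu(x)\xi(x)^2\qquad\text{for all }\xi\in\g^*\text{ near }0 .
\]
Let $\theta(\xi)=\sum_x\bar\mu(x)\min(1,\xi(x)^2)$. For $\xi$ near $0$ and almost every $r\le1$, the condition gives $r\,\partial_r\theta(r\xi)\ge c\,\theta(r\xi)$. So $\theta(\xi/R)\le\theta(\xi)/2$ for a fixed $R>1$. For large $t$, it follows that $\Xi_t\subset R\,\Xi_{2t}$ and $K_{2t}\subset R^dK_t$. Thus (F) holds, and Theorem \ref{T:3} and Proposition \ref{P:LLT} apply. The condition is preserved by finite convex combinations, and it requires neither regular variation nor pointwise bounds on $\bar\mu$.
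\end{exa}

\end{document}
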